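\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Tcal}{\mathcal{T}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{An absolute bound for the number of solutions of Thue--Mahler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
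\subjclass[2020]{Primary: 11D59; Secondary: 11D45, 11J97, 14H05}
\keywords{Thue--Mahler equations, Stewart's conjecture, Vojta's inequality, shared sets, correspondences}

\begin{abstract}
On a curve of genus at most one with infinitely many rational points, we bound by an absolute constant the number of rational functions over $\Q$ under which a large finite set has the same preimage. We give three applications. First, Vojta's inequality, a proof of which was recently announced, implies Stewart's conjecture of 1991: one absolute constant bounds the number of coprime solutions of $F(x,y)=m$, for every binary form $F$ of degree $d\ge3$ with non-zero discriminant and all large $m$. We obtain the same for Thue--Mahler equations, with a constant independent of the primes. Secondly, for large $d$ we prove unconditionally that such a bound holds for all but $O_F(X^{4/d^{3/2}})$ integers $|m|\le X$. Thirdly, for large $d$ we prove the analogue of the conjecture over $\Q(t)$.
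\end{abstract}

\maketitle

\section{Introduction}

This article is about the number of solutions of Thue--Mahler equations. We look for a bound that depends neither on the form, nor on its degree, nor on the primes involved. The bound comes from a theorem on rational functions, and we explain its arithmetic consequences first.

\subsection{Stewart's conjecture}
Let $F\in\Z[x,y]$ be a binary form of degree $d\ge 3$ with non-zero discriminant, and let $m\neq0$ be an integer. An integer solution of $F(x,y)=m$ is \emph{primitive} if $\gcd(x,y)=1$. In Mahler's variant, $m$ is multiplied by an arbitrary product of given primes. Two questions are classical: how large are the solutions, and how many are there?

The first was attacked with linear forms in logarithms, from Baker \cite{Baker} and Coates \cite{Coates} to the recent power saving of Pasten \cite{Pasten} in the cubic case. Since then OpenAI has announced proofs of the $abc$ conjecture \cite{OpenAI} and of Vojta's truncated height inequality (see \cite{Counting,Manin}), which would supersede these estimates asymptotically. We turn to the second question.

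For irreducible $F$, Bombieri and Schmidt \cite{BS} bounded the number of primitive solutions by $O(d^{1+s})$, where $s$ is the number of prime factors of $m$. Stewart \cite{Stewart} showed that only the prime factors of a suitable divisor of $m$ need be counted. Evertse's bound \cite{Evertse} for Thue--Mahler equations is also exponential in the number of primes. Stewart proposed that much more is true.

\begin{conjecture}[Stewart \cite{Stewart}]\label{ConjStewart}
There is an absolute constant $c_0$ such that, for every $F$ as above and every $m$ large enough in terms of $F$, the equation $F(x,y)=m$ has at most $c_0$ primitive solutions.
\end{conjecture}

For each fixed $d\ge4$, the work of Caporaso, Harris and Mazur \cite{CHM} derives from the Bombieri--Lang conjecture a bound depending on $d$. The difficulty is to remove that dependence. Vojta's inequality does not limit the rational points on rational or elliptic curves in the surface $F(x,y)=F(u,v)$. Such curves do occur, and each may supply a new solution for infinitely many $m$. We control them for all forms at once.

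\begin{theorem}[Absolute bound for Thue--Mahler equations]\label{ThmTM}
Assume Vojta's inequality (Conjecture \ref{ConjVojta}). There is an absolute constant $c_0$ with the following property. Let $F\in\Z[x,y]$ be a binary form of degree at least $3$ with non-zero discriminant, and let $p_1,\dots,p_r$ be primes, $r\ge0$. For all but finitely many non-zero integers $m$ coprime to the $p_i$, the equation
$$
F(x,y)=wm
$$
has at most $c_0$ solutions in integers $x,y,w$ with $\gcd(x,y)=1$ and $w\neq0$ supported on the $p_i$. In particular, Conjecture \ref{ConjStewart} holds.
\end{theorem}

We have not checked the announced proof of Vojta's inequality, so we keep it as a hypothesis. \emph{All the other theorems of this article are unconditional.}

\subsection{Unconditional bounds}
The number of integers $|m|\le X$ represented by $F$ has order $X^{2/d}$; Stewart and Xiao \cite{SX} give an asymptotic formula, with an error exponent close to $1/d$ for large $d$. The possible exceptions to Stewart's bound are much sparser.

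\begin{theorem}[Exceptional set]\label{ThmExc}
There are absolute constants $d_0,c_1$ such that, for every $F$ as above of degree $d\ge d_0$, the number of integers $0<|m|\le X$ for which $F(x,y)=m$ has more than $2c_1$ primitive solutions is $O_F(X^{4/d^{3/2}})$.
\end{theorem}

Over $\Q(t)$ there are no exceptions, and coprimality is not needed.

\begin{theorem}[Thue equations over $\Q(t)$]\label{ThmFF}
For every $F$ as above of degree $d\ge d_0$ and every non-zero $m\in\Q(t)$, the equation $F(x,y)=m$ has at most $2c_1$ solutions $x,y\in\Q(t)$ with $(x:y)$ non-constant.
\end{theorem}

\subsection{Shared sets}
Let $\phi_1,\dots,\phi_\nu$ be non-constant rational functions on a smooth projective curve $Y$. We say that they \emph{share} a finite set $Z\subset\Pro^1(\C)$ if, for all $i,j$ and every point $P$ at which both $\phi_i$ and $\phi_j$ are unramified,
$$
\phi_i(P)\in Z\iff \phi_j(P)\in Z .
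$$
This holds in particular if the sets $\phi_i^{-1}(Z)$ coincide. The following is our main result.

\begin{theorem}[Shared sets over $\Q$]\label{ThmQ}
There are absolute constants $d_0,c_1$ with the following property. Let $Y/\Q$ be a curve of genus at most one with infinitely many rational points. If $\nu$ distinct non-constant functions in $\Q(Y)$ share a set of at least $d_0$ points, then $\nu\le c_1$.
\end{theorem}

There is no such bound over $\C$. The functions $\zeta t$ with $\zeta^d=1$ share the $d$-th roots of unity. On an elliptic curve, the translates of the $x$-coordinate by a finite subgroup share arbitrarily large sets, so Theorem \ref{ThmQ} must involve the boundedness of torsion. In both examples the functions agree after composition with one rational function. This is always the case.

\begin{theorem}[Shared sets over $\C$]\label{ThmC}
There are absolute constants $d_0,\nu_0$ with the following property. If $\nu\ge\nu_0$ distinct non-constant rational functions $\phi_i$ on a complex curve of genus at most one share a set of $d\ge d_0$ points, then there is a non-constant $\psi\in\C(T)$ of degree at most $\nu_0d$ with
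$$
\psi\circ\phi_1=\dots=\psi\circ\phi_\nu .
$$
\end{theorem}

For polynomials, shared sets were studied by Dinh \cite{Dinh} and Pakovich \cite{Pakovich} using potential theory. For rational or meromorphic functions, the results we know impose conditions on $Z$, such as genericity \cite{SZ} or few critical points for its defining polynomial \cite{FR,Fujimoto}. Here $Z$ and the degrees of the $\phi_i$ are arbitrary. Our constants are very large.

\subsection{About the proofs}
The $\phi_i$ define a correspondence on $\Pro^1$. We study the graph of its generic orbit (see \cite{Bellaiche} for graphs of correspondences), and Theorem \ref{ThmC} amounts to the finiteness of this graph.

We start from a logarithmic derivative $H$ that is familiar in the uniqueness theory of meromorphic functions \cite{FR,Fujimoto}. There it is arranged to vanish at the shared points, which requires a special $Z$. For arbitrary $Z$ we observe that $H$ still satisfies a linear relation at each shared point. An auxiliary polynomial in the style of Thue and Stepanov turns these relations into a differential equation. It has bounded degree in the derivatives, and it holds for all iterates of the correspondence up to a length proportional to $d$. This is the main new step. If the graph is large, the equation produces an invariant connection, and its residues lead to a contradiction.

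To pass to Theorem \ref{ThmQ} we must bound the number of rational points in the fibres of $\psi$. For polynomials this problem was treated by Carney, Hortsch and Zieve \cite{CHZ}. We prove the crude statement that we need by the averaging argument of Coulhon and Saloff-Coste \cite{CSC} and Merel's theorem. The finitely many small degrees in Theorem \ref{ThmTM} are handled with powers of a variety, following the idea of \cite{CHM}.

\subsection{Notation}
Implied constants are absolute unless a subscript says otherwise. Curves are smooth, projective and geometrically connected unless stated otherwise. For a divisor $D$ with real coefficients, $\|D\|$ is the sum of the absolute values of its coefficients. A finite set is identified with the corresponding reduced divisor. The coordinate on $\Pro^1$ is $T$.

\section{Preliminaries}

\subsection{Diophantine input}
We use the following form of \cite[Conjecture 2.3]{Vojta}. Heights $h_L$, the truncated counting function $N^{(1)}$ and the logarithmic discriminant $\disc(P)$ are all divided by the degree of $\Q(P)$.

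\begin{conjecture}[Vojta's inequality]\label{ConjVojta}
Let $X/\Q$ be a smooth projective variety, $D$ a simple normal crossings divisor, $L$ an ample divisor, $s\ge1$ and $\epsilon>0$. There is a proper Zariski closed subset $W\subset X$ such that all $P\in X(\overline\Q)\setminus(W\cup D)$ of degree at most $s$ satisfy
$$
h_{K_X+D}(P)\le N^{(1)}(D,P)+\disc(P)+\epsilon h_L(P)+O(1),
$$
with a constant independent of $P$.
\end{conjecture}

With $D=0$ and $s=1$, it shows that the rational points of a smooth surface of degree at least $5$ in $\Pro^3$ are not Zariski dense.

We also use Faltings' theorem on curves of genus at least two, Roth's theorem, and Merel's theorem \cite{Merel} that the torsion of an elliptic curve over a number field is bounded in terms of the degree of the field. Finally, Theorem \ref{ThmExc} needs the following, which is \cite[Theorems 11 and 12]{HB}.

\begin{theorem}[Colliot-Th\'el\`ene, Heath-Brown]\label{ThmHB}
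A smooth surface $S\subset\Pro^3_\Q$ of degree $d\ge3$ contains finitely many curves, possibly singular, of degree at most $d-2$. Outside them it has $O_{S,\epsilon}(B^{3/\sqrt d+2/(d-1)+\epsilon})$ rational points of height at most $B$.
\end{theorem}

\subsection{Ramification}
From here to the end of Section \ref{SecQ}, $Y$ is a complex curve of genus at most one and $\phi_1,\dots,\phi_\nu$ are distinct non-constant functions on it. Let $k_i=\deg\phi_i$, let $e_i(P)$ be the ramification index of $\phi_i$ at $P$, and let $R_i=\sum(e_i(P)-1)P$. By Riemann--Hurwitz, $\deg R_i\le 2k_i$. For a real divisor $\mu$ on $\Pro^1$ put
$$
\partial\mu=\max_{i,j}\frac{\|\phi_i^*\mu-\phi_j^*\mu\|}{k_i}.
$$

If $\phi_i$ or $\phi_j$ ramifies at $P$, then $\max\{e_i(P),e_j(P)\}\le 2(e_i(P)-1)+2(e_j(P)-1)$. Summing over these points gives
\begin{equation}\label{EqRam}
\sum_{P\in\supp(R_i+R_j)}\max\{e_i(P),e_j(P)\}\le4(k_i+k_j).
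\end{equation}
So every shared set $Z$ satisfies $\|\phi_i^*Z-\phi_j^*Z\|\le4(k_i+k_j)$. If some set of $d\ge12$ points is shared, comparing degrees gives
\begin{equation}\label{EqDeg}
k_j\le(1+12/d)k_i\le2k_i ,
\end{equation}
and then $\partial Z\le12$ for every shared set $Z$. Intersections and differences of shared sets are shared.

\subsection{The graph}
Let $\Omega$ be an algebraic closure of $\C(x)$. If $u\in\Omega$ lies in the function field of a curve $C$ on which $x$ is defined, its height $h(u)=\deg u/\deg x$ does not depend on $C$. Both $h(u+v)$ and $h(uv)$ are at most $h(u)+h(v)$.

Make $\Omega\setminus\C$ into a graph by joining $\phi_i(t)$ to $\phi_j(t)$ for all $i\ne j$ and all non-constant $t\in Y(\Omega)$. The group $\mathrm{Aut}(\Omega/\C)$ acts on this graph and is transitive on vertices. Let $B_n$ be the ball of radius $n$ about $x$. It is finite.

\begin{lemma}[Growth]\label{LemGrowth}
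If some vertex is at distance $n$ from $x$, then $\#B_n\ge\nu n/3$.
\end{lemma}
\begin{proof}
Every vertex is of the form $\phi_1(t)$, and the $\phi_j(t)$ are distinct. So every ball of radius one has at least $\nu$ elements. On a geodesic $x=y_0,\dots,y_n$, the balls of radius one about the $y_{3a}$ with $3a<n$ are disjoint and lie in $B_n$.
\end{proof}

\begin{lemma}[Transport along paths]\label{LemPath}
Suppose that a set of $d\ge12$ points is shared, and let $n\le d/12$. Let $C$ be a curve over whose function field all edges within $B_n$, and the corresponding points $t$, are defined. Let $y\in B_n$.
\begin{itemize}
\item[(a)] We have $h(y)\le3$. If $y=\phi_i(t)$ and $u\in\C(Y)$ has degree at most $Ak_i$, then $h(u(t))\le3A$.
\item[(b)] For every real divisor $\mu$ on $\Pro^1$ we have $\|x^*\mu-y^*\mu\|\le3n\,\partial\mu\cdot\deg x$ on $C$.
\item[(c)] Let $Z\subset\C$ be any shared set. Call $P\in C$ \emph{regular} if $x(P),y(P)\in Z$ and $y-y(P)$ is a power series in $x-x(P)$ with non-zero linear term. Suppose that $g\in\C(C)$ is a power series in $x-x(P)$ without constant term at every regular point. If $h(g)<\#Z-36n$, then $g=0$.
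\end{itemize}
\end{lemma}
\begin{proof}
Choose a path $x=y_0,\dots,y_s=y$ with $s\le n$. Its $a$-th edge has the form $y_{a-1}=\phi_i(t_a)$, $y_a=\phi_j(t_a)$, where $i,j$ depend on $a$ and $t_a:C\to Y$ has degree $\deg y_{a-1}/k_i$. By \eqref{EqDeg}, $h(y_a)\le(1+12/d)^a\le3$. This proves (a). Summing the inequalities $\|y_{a-1}^*\mu-y_a^*\mu\|\le\partial\mu\cdot\deg y_{a-1}$ gives (b).

For (c), let $x(P)\in Z$. If at each step both functions are unramified at $t_a(P)$, then $P$ is regular. Otherwise let $a$ be the first step where this fails. Then $x$ and $y_{a-1}=\phi_i\circ t_a$ have the same ramification index at $P$. By \eqref{EqRam}, these indices add up, for a given $a$, to at most
$$
4(k_i+k_j)\deg t_a\le36\deg x .
$$
Thus the sum of $\ord_P(x-x(P))$ over regular points is at least $(\#Z-36n)\deg x$. A non-zero $g$ would have at least that many zeros.
\end{proof}

\section{Shared sets over $\C$}\label{SecC}

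\subsection{Setup}
Let $Z$ be a shared set of $d\ge12$ points. Composing all the $\phi_i$ with one M\"obius transformation, we may assume $Z\subset\C$. For $M\ge1$ consider the condition
\begin{equation}\label{EqG}
\#B_n\ge Mn\qquad\text{for all }1\le n\le d .
\end{equation}

\begin{proposition}\label{PropMain}
There are absolute constants $d_0,M_0$ such that \eqref{EqG} fails whenever $d\ge d_0$ and $M\ge M_0$.
\end{proposition}

We assume \eqref{EqG} until the end of Section \ref{SecRes}. Put
$$
f(T)=\prod_{z\in Z}(T-z),\qquad \omega=\frac{dT}{f(T)^2},\qquad
\gamma_{ij}=\frac{d\phi_j}{d\phi_i},\qquad
\beta_{ij}=\frac{d\log(\phi_j^*\omega/\phi_i^*\omega)}{d\phi_i}.
$$
Since $\dv(d\phi_i)=R_i-2\phi_i^*\infty$, we have $\deg\gamma_{ij}\le2k_i+2k_j\le6k_i$.

Because $Z$ is shared, $\phi_j^*\omega/\phi_i^*\omega$ has no zero or pole at points where $\phi_i,\phi_j$ are finite and unramified. Its logarithmic differential therefore has at most $3(k_i+k_j)\le9k_i$ poles, all simple. Hence $\deg\beta_{ij}\le11k_i$. It is essential that this bound does not involve $d$.

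For a non-zero rational $1$-form $\omega_0$ on $\Pro^1$ put $\alpha_{ij}=\phi_j^*\omega_0/\phi_i^*\omega_0$. We call $\omega_0$ \emph{$A$-admissible} if $\|\dv\omega_0\|\le Ad$ and $\deg\alpha_{ij}\le Ak_i$ for all $i,j$. For instance, $dT$ is $6$-admissible. To each vertex $y$ we attach
$$
\lambda_y=\frac{x^*\omega_0}{y^*\omega_0},\qquad H_y=\frac{d\log(x^*\omega/y^*\omega)}{dy},
$$
which are elements of $\Omega$. For $y=\phi_i(t)$ and $y'=\phi_j(t)$, the chain rule gives
\begin{equation}\label{EqCocycle}
\lambda_y=\alpha_{ij}(t)\lambda_{y'},\qquad H_y=\gamma_{ij}(t)H_{y'}+\beta_{ij}(t).
\end{equation}
If $\omega_0$ is $A$-admissible, Lemma \ref{LemPath}(a) now yields
\begin{equation}\label{EqHeights}
h(\lambda_y)\le3An,\qquad h(H_y)\le51n\qquad(y\in B_n,\ n\le d/12).
\end{equation}

\subsection{Outline of the argument}
We first show that \eqref{EqG} rules out invariant differentials of moderate complexity. Next we show that a polynomial relation among $y,\lambda_y,H_y$ on a large ball must come from an invariant connection, that is, from a rational $1$-form $\xi$ on $\Pro^1$ with
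\begin{equation}\label{EqConn}
\phi_j^*\xi-\phi_i^*\xi=d\log(\phi_j^*\omega/\phi_i^*\omega)\qquad\text{for all }i,j .
\end{equation}
An auxiliary polynomial provides such a relation, with $\xi$ regular at most points of $Z$. The double poles of $\omega$ then have to be balanced on a second shared set. That set yields an invariant differential after all.

\subsection{Invariant differentials}
A rational $N$-differential $q=\rho(T)\,dT^N$ is \emph{invariant} if $\phi_i^*q$ does not depend on $i$.

\begin{lemma}\label{LemDiff}
Let $A\ge1$. If $d$ and $M$ are large enough in terms of $A$, there is no non-zero invariant $N$-differential $q$ with $1\le N\le A$ and $\|\dv q\|\le Ad$.
\end{lemma}
\begin{proof}
Suppose that $q$ exists, and put $\theta(Q)=\ord_Qq+N$. Then
$$
\theta_Y(P):=e_i(P)\,\theta(\phi_i(P))=\ord_P\phi_i^*q+N
$$
does not depend on $i$. Let $D$ be the divisor of zeros of $q$. The coefficient of $\phi_i^*D$ at $P$ is $\max\{\theta_Y(P)-Ne_i(P),0\}$, so $\partial D\le6N$. The set $Z^+=\{z\in Z:\theta(z)>0\}$ is shared.

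Put $\mu=D+Z^+$. Then $\partial\mu\le18A$, and $\theta>0$ on $\supp\mu$. Since $q$ has a pole of order at least $N$ at each point of $Z\setminus Z^+$ and $\deg\dv q=-2N$, we have $\deg\mu\ge d-2N\ge d/2$.

Take $n=\lfloor d/(216A)\rfloor$. For $y\in B_n$, Lemma \ref{LemPath}(b) gives $\|x^*\mu-y^*\mu\|\le\frac12\deg x^*\mu$. So at least half of the divisor $x^*\mu$ lies on points $P$ with $y(P)\in\supp\mu$. Averaging over $y$, we find one point $P\in C$ such that $y(P)\in\supp\mu$ for at least half of the $y\in B_n$.

Fix $Q\in\supp\mu$. We claim that at most $\theta(Q)$ of these $y$ have $y(P)=Q$. As $\theta(Q)>0$, integrating $q^{1/N}$ term by term gives a formal coordinate $v$ at $Q$ in which $q=v^{\theta(Q)}(dv/v)^N$. By invariance $y^*q=x^*q$. Hence the series $g=v(y)^{\theta(Q)}$ at $P$ has positive order and satisfies
$$
\bigl(d(g^{1/N})\bigr)^N=(\theta(Q)/N)^N\,x^*q .
$$
There is no constant of integration, so this determines $g$. The claim follows.

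Thus $Mn\le\#B_n\le2\sum_{Q\in\supp\mu}\theta(Q)\le6A^2d$, which is false for large $M$.
\end{proof}

\subsection{From a relation to a connection}
Put $\ell=254$. Let $\Rcal(n,D)$ be the set of $\Pcal\in\C(x)[T,U,V]$ with $\deg_T\Pcal\le D$ and $\deg_U\Pcal,\deg_V\Pcal\le\ell$ such that
$$
\Pcal(y,\lambda_y,H_y)=0\qquad\text{for all }y\in B_n .
$$
This set depends on $\omega_0$.

\begin{lemma}\label{LemRel}
Let $A\ge11$ be an integer, let $\omega_0$ be $A$-admissible, and let $d$ and $M$ be large enough in terms of $A$. Suppose that $d/A\le n\le d$ and that $\Rcal(n,Ad)$ contains a non-zero element. Then every such element involves $V$. Moreover, \eqref{EqConn} has a solution $\xi=\eta(T)\,dT$ with $\deg\eta\ll_Ad$.
\end{lemma}
\begin{proof}
Regard the polynomials as polynomials in $U,V$ over $\C(x)[T]$. Order the monomials first by their degree in $V$ and then by their degree in $U$. The sets $\Rcal_s=\Rcal(n-s,5^sAd)$ increase with $s$. So for some $s<(\ell+1)^2$, the least leading monomial of a non-zero element is the same in $\Rcal_s$ and $\Rcal_{s+1}$. Call it $U^aV^b$. Choose $\Pcal\in\Rcal_s$ with this leading monomial, let $p(T)$ be its leading coefficient, and put $D=5^sAd$.

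\emph{Step 1: $\Pcal$ is invariant up to a factor.} Fix $i\neq j$ and put
$$
\Pcal^{ij}=\Pcal(\phi_i,\ \alpha_{ij}U,\ \gamma_{ij}V+\beta_{ij}).
$$
Its coefficients lie in $\C(x)\otimes_\C\C(Y)$, and its leading monomial is again $U^aV^b$. As functions on $Y$, the coefficients have poles bounded by an effective divisor $E$ with
$$
\deg E\le(D+3\ell A)k_i\le(4D-2)k_j .
$$
For $g\in H^0(Y,4D\phi_j^*\infty-E)$, let $\Pcal_g$ be the coefficientwise trace of $g\Pcal^{ij}$ from $\C(Y)$ to $\C(\phi_j)$, written in the variable $T=\phi_j$. It is a polynomial of degree at most $4D$ in $T$. For $y'\in B_{n-s-1}$, equation \eqref{EqCocycle} gives
$$
\Pcal_g(y',\lambda_{y'},H_{y'})=\sum_{\phi_j(t)=y'}g(t)\,\Pcal\bigl(\phi_i(t),\lambda_{\phi_i(t)},H_{\phi_i(t)}\bigr)=0 .
$$
Let $p_g$ be the coefficient of $U^aV^b$ in $\Pcal_g$. Then $p\Pcal_g-p_g\Pcal$ lies in $\Rcal_{s+1}$, and all its monomials are smaller than $U^aV^b$. So it is zero, and $\Pcal_g$ is proportional to $\Pcal$.

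The divisor $4D\phi_j^*\infty-E$ has degree at least $2k_j$, and $Y$ has genus at most one. By Riemann--Roch, its sections take arbitrary values on a general fibre of $\phi_j$. They therefore span $\C(Y)$ over $\C(\phi_j)$. As the trace form is non-degenerate, $\Pcal^{ij}$ is proportional to $\Pcal(\phi_j,U,V)$.

\emph{Step 2: $b\ge1$.} Suppose $b=0$. If $\Pcal=p(T)U^a$, then $p$ vanishes on $B_{n-s}$. This is impossible, since $\#B_{n-s}\ge Md/(2A)>D$. So $\Pcal$ has a second term $p_1(T)U^{a-N}$ with $1\le N\le\ell$.

Specialize $x$ to a general complex number, which preserves the proportionality of Step 1. With $\rho=p_1/p\in\C(T)$, it gives $\rho(\phi_i)=\alpha_{ij}^N\rho(\phi_j)$. Thus $q=\rho\,\omega_0^N$ is invariant and $\|\dv q\|\ll_Ad$, contrary to Lemma \ref{LemDiff}.

So $b\ge1$. By the minimality of $U^aV^b$, every non-zero element of $\Rcal(n,Ad)$ involves $V$.

\emph{Step 3: the connection.} Let $p_1$ be the coefficient of $U^aV^{b-1}$ in $\Pcal$. Specialize $x$ as before and put $\eta=p_1/(bp)$. Comparing the coefficients of $U^aV^b$ and $U^aV^{b-1}$ in Step 1 gives $\eta(\phi_i)+\beta_{ij}=\gamma_{ij}\,\eta(\phi_j)$. After multiplication by $d\phi_i$, this is \eqref{EqConn}.
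\end{proof}

\subsection{The auxiliary polynomial}

\begin{lemma}\label{LemAux}
There is an absolute constant $d_1\ge12$ such that, if $d,M\ge d_1$, then \eqref{EqConn} has a solution $\xi=\eta(T)\,dT$ with $\deg\eta\le d/8$.
\end{lemma}
\begin{proof}
Take $\omega_0=dT$, so that $\lambda_y=dx/dy$. Near $z\in Z$ write
$$
\omega=a(z)\bigl((T-z)^{-2}+c(z)(T-z)^{-1}+\cdots\bigr)dT,\qquad a(z)\ne0 .
$$
Let $P$ be regular for $y$, with $x(P)=z$ and $y(P)=z'$, and put $\lambda=\lambda_y(P)$. Residues do not depend on the coordinate, so in terms of $w=y-z'$ we have
$$
x^*\omega=a(z)\bigl(\lambda^{-1}w^{-2}+c(z)w^{-1}+\cdots\bigr)dw .
$$
Hence $x^*\omega/y^*\omega$ is a non-zero constant times $1+(c(z)\lambda-c(z'))w+\cdots$. It follows that $\lambda_y$ and $H_y$ are power series in $x-z$, and that
\begin{equation}\label{EqLine}
H_y(P)=c(z)\lambda_y(P)-c(z').
\end{equation}

Let $L=\lfloor d/8\rfloor$. We seek a non-zero $\Pcal\in\C[X,T,U,V]$, of degree at most $L$ in each of $X,T$ and at most $127$ in each of $U,V$, such that
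$$
\Pcal\bigl(z,z',U,c(z)U-c(z')\bigr)=0\ \text{ in }\C[U]\qquad\text{for all }z,z'\in Z .
$$
These are at most $255d^2$ linear conditions on $128^2(L+1)^2>256d^2$ coefficients. So $\Pcal$ exists.

Let $n=\lfloor d/20000\rfloor$ and $y\in B_n$, and put $g=\Pcal(x,y,\lambda_y,H_y)$. By \eqref{EqLine}, at every regular point $g$ is a power series in $x-z$ without constant term. By \eqref{EqHeights},
$$
h(g)\le4L+127(18+51)n<d-36n .
$$
So $g=0$ by Lemma \ref{LemPath}(c). Lemma \ref{LemRel} now gives a solution $\xi=\eta\,dT$ of \eqref{EqConn} with $\deg\eta\ll d$.

It remains to improve the degree. Write $\eta=u/v$ in lowest terms. Summing \eqref{EqConn} along a path gives $H_y=\eta(x)\lambda_y-\eta(y)$ for all $y\in B_n$. Therefore
$$
v(T)^{127}\,\Pcal\bigl(x,T,U,\eta(x)U-\eta(T)\bigr)
$$
lies in $\Rcal(n,Ad)$ for an absolute constant $A$. It does not involve $V$, so it is zero by Lemma \ref{LemRel}. By Gauss's lemma, the primitive polynomial $v(T)(V-\eta(x)U)+u(T)$ divides $\Pcal(x,T,U,V)$ in $\C(x)[T,U,V]$. Hence $\deg u,\deg v\le L$.
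\end{proof}

\subsection{Residues: proof of Proposition \ref{PropMain}}\label{SecRes}
Take $\xi$ from Lemma \ref{LemAux}. For $Q\in\Pro^1$ put
$$
r(Q)=\ord_Q\omega-\Res_Q\xi .
$$
Then $\sum_Qr(Q)=-2$. Away from $\infty$ and the poles of $\eta$, we have $r=-2$ on $Z$ and $r=0$ off $Z$. Taking residues in \eqref{EqConn} shows that
\begin{equation}\label{EqResidue}
e_i(P)\bigl(r(\phi_i(P))+1\bigr)\quad\text{does not depend on }i .
\end{equation}
So the set $Z'=\{Q:\re r(Q)>0\}$ is shared. It has at most $d/8+1$ points.

\emph{Case 1: $\#Z'\ge d_1$.} Condition \eqref{EqG} also holds with $\#Z'$ in place of $d$. Apply Lemma \ref{LemAux} to $Z'$, in a coordinate in which $\infty\notin Z'$. We obtain forms $\omega',\xi'$ satisfying \eqref{EqConn}, whose function $r'$ equals $-2$ at some $Q\in Z'$. The $1$-form
$$
q=\xi-\xi'-d\log(\omega/\omega')
$$
is invariant and has $\|\dv q\|\ll d$. Its residue at $Q$ is $r'(Q)-r(Q)\neq0$. This contradicts Lemma \ref{LemDiff}.

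\emph{Case 2: $\#Z'<d_1$.} Put $\mu=\sum_{Q\in Z'}\re r(Q)\,Q$. Then $\deg\mu\ge2\cdot\frac78d-2\ge d$. If $\theta_Y(P)$ denotes the real part of \eqref{EqResidue}, the coefficient of $\phi_i^*\mu$ at $P$ is $\max\{\theta_Y(P)-e_i(P),0\}$. So $\partial\mu\le6$.

Round each coefficient of $(d/\deg\mu)\mu$ up or down to obtain an integral divisor $D$ of degree $d$ supported on $Z'$. Then $\partial D\le6+3d_1$. Let $g_0$ be a rational function with divisor $Z-D$, and take $\omega_0=dT/g_0$. We have $\alpha_{ij}=\gamma_{ij}\,g_0(\phi_i)/g_0(\phi_j)$, so $\omega_0$ is $A_1$-admissible with $A_1=24+3d_1$.

The set $Z_1=Z\setminus Z'$ is shared, and $\omega_0$ has a simple pole at each $z\in Z_1$, with residue $a_0(z)\neq0$. Let $P$ be regular for $y$ with respect to $Z_1$, with $x(P)=z$ and $y(P)=z'$. Then $\lambda_y$ is a power series in $x-z$ with constant term $a_0(z)/a_0(z')$.

Since $65(L+1)^2>d^2$, there is a non-zero $\Pcal\in\C[X,T,U]$, of degree at most $L=\lfloor d/8\rfloor$ in each of $X,T$ and at most $64$ in $U$, that vanishes at all the points $(z,z',a_0(z)/a_0(z'))$. For $y\in B_n$ with $n\le d/12$,
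$$
h\bigl(\Pcal(x,y,\lambda_y)\bigr)\le d/2+192A_1n .
$$
For $n=\lceil d/A\rceil$, with $A$ a large absolute constant and $d$ large, this is less than $\#Z_1-36n$. By Lemma \ref{LemPath}(c), $\Pcal(x,T,U)\in\Rcal(n,Ad)$. It does not involve $V$, contrary to Lemma \ref{LemRel}.

In both cases $d$ and $M$ only had to exceed absolute constants. \qed

\subsection{Proof of Theorem \ref{ThmC}}\label{SecProofC}
Let $d\ge d_0$ and $\nu\ge\nu_0:=3M_0$. By Proposition \ref{PropMain} there is $1\le n\le d$ with $\#B_n<M_0n\le\nu n/3$. By Lemma \ref{LemGrowth}, no vertex is at distance $n$ from $x$. So the connected component $\Ccal$ of $x$ is finite, and $\delta=\#\Ccal<M_0d$.

The coefficients of $\prod_{y\in\Ccal}(T-y)$ lie in $\C(x)$. By L\"uroth's theorem they generate a field $\C(\psi(x))$. For each $y\in\Ccal$, some automorphism of $\Omega/\C$ sends $x$ to $y$. It preserves $\Ccal$, so it fixes $\psi(x)$. Thus $\Ccal$ is exactly the set of conjugates of $x$ over $\C(\psi(x))$, and $\deg\psi=\delta$. Taking $t$ with $\phi_1(t)=x$ gives $\psi\circ\phi_j=\psi\circ\phi_1$ for all $j$. \qed

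\medskip
If $Y$ and the $\phi_i$ are defined over $\Q$, every automorphism of $\C$ extends to an automorphism of $\Omega$ that fixes $x$ and preserves the graph. The coefficients above then lie in $\Q(x)$, and we may take $\psi\in\Q(T)$.

\section{From Theorem \ref{ThmC} to Theorem \ref{ThmQ}}\label{SecQ}

We keep $\Ccal,\psi,\delta$ as in Section \ref{SecProofC}, and put $\Psi=\psi\circ\phi_i$. All the $\phi_i$ now have the same degree $k$, and $\delta\ge\nu$.

\subsection{The ramification of $\psi$}

\begin{lemma}\label{LemSig}
Suppose $\nu\ge5000$. One can attach weights $n_b$ to the branch points $b$ of $\psi$ so that they form one of the lists
$$
(\infty,\infty),\quad(2,2,\infty),\quad(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6),
$$
and so that every ramification index of $\psi$ above $b$ divides $n_b$ when $n_b$ is finite.
\end{lemma}
\begin{proof}
Let $\Tcal=\{t\in Y(\Omega):\Psi(t)=\psi(x)\}$. It has $\delta k$ elements, and each $\phi_i:\Tcal\to\Ccal$ is $k$-to-one. The group $G=\mathrm{Gal}(\Omega/\C(\psi(x)))$ preserves the graph and is transitive on both $\Ccal$ and $\Tcal$.

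For each $b\in\Pro^1(\C)$ fix a place of $\Omega$ at which $\psi(x)$ takes the value $b$. It specializes $\Ccal$ onto $\psi^{-1}(b)$ and $\Tcal$ onto $\Psi^{-1}(b)$, and the number of elements specializing to a point is its ramification index. If $y\in\Ccal$ specializes to $Q$, put $u_b(y)=1/e_\psi(Q)$. If $t\in\Tcal$ specializes to $P$, then $u_b(\phi_i(t))=e_i(P)/e_\Psi(P)$. Therefore
$$
\sum_b\sum_{t\in\Tcal}|u_b(\phi_i(t))-u_b(\phi_j(t))|=\sum_{P\in Y}|e_i(P)-e_j(P)|\le4k .
$$
Let $(y,y')$ be a random pair of vertices of $\Ccal$ at distance at most $n$, with a $G$-invariant distribution. Averaging a path over $G$ gives
\begin{equation}\label{EqAvg}
\sum_b\E\,|u_b(y)-u_b(y')|\le4n/\delta .
\end{equation}

\emph{The typical indices.} By Lemma \ref{LemGrowth}, $\Ccal$ has diameter at most $3\delta/\nu$. Apply \eqref{EqAvg} to independent uniform $y,y'$. For each $b$ we can then choose a value $1/e_b$ of $u_b$ such that
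\begin{equation}\label{EqTyp}
\sum_b\E\,|u_b(y)-1/e_b|\le12/\nu .
\end{equation}
The Riemann--Hurwitz formula for $\psi$ reads $\sum_b(1-\E\,u_b)=2-2/\delta$. Hence $\sum_b(1-1/e_b)<2+1/42$. A sum of this shape that exceeds $2$ is at least $2+1/42$, so
\begin{equation}\label{EqSig}
\sum_b(1-1/e_b)\le2 .
\end{equation}

\emph{The exceptional indices.} Fix $b$ with $e_b\le6$, allowing $e_b=1$. Let $J=\{y\in\Ccal:u_b(y)\neq1/e_b\}$. On $J$ we have $|u_b-1/e_b|\ge1/42$, so $\#J\le\delta/2$ by \eqref{EqTyp}.

Suppose $J\ne\emptyset$, and let $n$ be least with $\#B_n\ge2\#J$. By Lemma \ref{LemGrowth}, $n\le1+6\#J/\nu$. Take $y$ uniform in $\Ccal$ and $y'$ uniform in the ball of radius $n$ about $y$. With probability at least $\#J/(2\delta)$ we have $y\in J$ and $y'\notin J$. So \eqref{EqAvg} gives $\#J\le336n$, and hence $\#J\le672$.

Suppose now that some $y_0\in J$ has an index $1/u_b(y_0)$ that does not divide $e_b$. There are $\nu k$ elements $t\in\Tcal$ such that $\phi_j(t)=y_0$ for some $j$, because the $\phi_j(t)$ are distinct. Let such a $t$ specialize to $P$. Then $e_\Psi(P)\nmid e_b$. For at least $\nu-672$ indices $i$ we have $\phi_i(t)\notin J$, that is, $e_\Psi(P)=e_i(P)e_b$. For these $i$ we get $e_i(P)\ge2$ and $(e_i(P)-1)/e_\Psi(P)\ge1/12$. Summing over $t$ and $i$,
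$$
2k\nu\ge\sum_i\deg R_i\ge\nu k(\nu-672)/12,
$$
which is false. So if $e_b\le6$, all indices above $b$ divide $e_b$. In particular, the branch points are exactly the $b$ with $e_b>1$.

\emph{Conclusion.} We go through the solutions of \eqref{EqSig}. There are at least two branch points. If there are two, take $(\infty,\infty)$. If the $e_b$ are $(2,2,e)$, take $(2,2,\infty)$. In the cases $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$, the monodromy group of $\psi$ would have order at most $60<\delta$, which is impossible. The remaining solutions are the last four lists, with $n_b=e_b$.
\end{proof}

\subsection{Torsion: proof of Theorem \ref{ThmQ}}
We may assume $\nu\ge\max\{\nu_0,5000\}$. Then $\psi\in\Q(T)$ and Lemma \ref{LemSig} applies. There are at most four branch points, so they are all defined over a field $K_1$ of degree at most $24$. We may assume that none of them is $\infty$.

Define a cover $T'$ of the target of $\psi$ over $K_1$ as follows.
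\begin{itemize}
\item For $(\infty,\infty)$, remove the two branch points.
\item For $(2,2,\infty)$, take a double cover branched at the first two points and remove the two points above the third.
\item In the other cases, take the smooth projective model of $u^N=\prod_b(T-b)^{N/n_b}$, where $N=\max n_b$.
\end{itemize}
The cover has degree at most $6$, and $T'$ is either a curve of genus one or a curve of genus zero with two points removed. Let $X'$ be the normalization of the pull-back of $\psi$ to $T'$. By Lemma \ref{LemSig} and Abhyankar's lemma, $X'\to T'$ is finite \'etale. Also, $X'$ has at most $6$ geometric components.

Choose $t_0\in Y(\Q)$ such that the $\phi_i(t_0)$ are distinct and $\Psi(t_0)$ is not a branch point. Choose $b'\in T'$ above $\Psi(t_0)$. It is defined over an extension $K$ of $K_1$ with $[K:\Q]\le144$. The pairs $(\phi_i(t_0),b')$ are $\nu$ distinct points of $X'(K)$ above $b'$. At least $\nu/6$ of them lie on one geometric component $X''$, which is then defined over $K$.

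Take one of these points as the origin of $X''$, and $b'$ as the origin of $T'$. Then $X''\to T'$ is an isogeny of elliptic curves or of one-dimensional tori, and our points lie in its kernel. In the first case, Merel's theorem bounds their number. In the second, they are roots of unity in a field of degree at most $288$. So $\nu$ is bounded by an absolute constant. \qed

\section{From shared sets to Thue--Mahler equations}

Let $d_0\ge100$ and $c_1$ be as in Theorem \ref{ThmQ}, and let $Z\subset\Pro^1(\C)$ be the set of the $d$ zeros of $F$.

\subsection{Solutions on curves}

\begin{lemma}\label{LemShare}
Let $(x_i,y_i)$ be pairs of rational functions on a curve $Y$, with $\phi_i=(x_i:y_i)$ non-constant. If the functions $F(x_i,y_i)$ differ only by non-zero constant factors, then the $\phi_i$ share $Z$.
\end{lemma}
\begin{proof}
We have $\dv F(x_i,y_i)=\phi_i^*Z+d\min\{\dv x_i,\dv y_i\}$. So $\phi_i^*Z\equiv\phi_j^*Z\pmod d$. Where both maps are unramified, the coefficients of these divisors are $0$ or $1$, and so they agree.
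\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFF}]
A ratio $(x:y)$ comes from at most two solutions. Apply Lemma \ref{LemShare} and Theorem \ref{ThmQ} with $Y=\Pro^1$.
\end{proof}

Put $\nu=c_1+1$. For $a=(a_1,\dots,a_\nu)\in(\Q^\times)^\nu$, let $\mathcal{U}_a\subset\Pro^{2\nu-1}$ be the locus where
$$
a_1F(x_1,y_1)=\dots=a_\nu F(x_\nu,y_\nu)\neq0
$$
and the ratios $\phi_i=(x_i:y_i)$ are distinct. For $j\ge2$, it projects to the smooth surface $S_j\subset\Pro^3$ given by $a_1F(x_1,y_1)=a_jF(x_j,y_j)$.

\begin{proposition}\label{PropCurves}
Let $d\ge d_0$, and let $\Sigma_j\subset S_j$ be proper closed subsets. Only finitely many points of $\mathcal{U}_a(\Q)$ project into $\Sigma_j$ for every $j\ge2$.
\end{proposition}
\begin{proof}
Otherwise the Zariski closure of these points has a component $Y_0$ of positive dimension. It has dense rational points, so it is geometrically irreducible. The map $(\phi_i)_i$ has finite fibres on $\mathcal{U}_a$, so some $\phi_i$ is non-constant on $Y_0$.

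Suppose that exactly one of $\phi_1,\phi_j$ is constant on $Y_0$. Then the image of $Y_0$ in $S_j$ is dense in a smooth plane curve $F(u,v)=cz^d$ with $c\neq0$. This contradicts Faltings' theorem. So all the $\phi_i$ are non-constant.

Since $\dim\Sigma_j\le1$, each $\phi_j$ is algebraic over $\Q(\phi_1)$. Hence $Y_0$ has dimension one, and by Faltings' theorem its smooth projective model has genus at most one. The $\nu>c_1$ functions $\phi_i$ on it share $Z$ by Lemma \ref{LemShare}. This contradicts Theorem \ref{ThmQ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmExc}]
Take $a=(1,\dots,1)$, and let $\Sigma_j$ be the union of the curves of degree at most $d-2$ on $S_j$. An integer $m$ with more than $2c_1$ primitive solutions has $\nu$ of them with distinct ratios. These give a point of $\mathcal{U}_a(\Q)$, and $(x_1:y_1)$ determines $|m|$. By Proposition \ref{PropCurves}, for all but finitely many such $m$ this point has a projection outside some $\Sigma_j$.

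By Roth's theorem, the solutions with $0<|m|\le X$ have size $O_{F,\epsilon}(X^{1/(d-2)+\epsilon})$. Theorem \ref{ThmHB} bounds the number of possible projections, and the result follows because
$$
\frac{1}{d-2}\Bigl(\frac3{\sqrt d}+\frac2{d-1}\Bigr)<\frac4{d^{3/2}}\qquad(d\ge100).\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{ThmTM}}
We now assume Conjecture \ref{ConjVojta}. For fixed $m$, a ratio $(x:y)$ comes from at most two solutions $(x,y,w)$. Conversely, the ratio determines $|m|$, which is the part of $|F(x,y)|$ coprime to the $p_i$.

\emph{Large degree.} Let $d\ge d_0$. The rational points of the surfaces $S_j$ are not Zariski dense. So Proposition \ref{PropCurves} shows that $\mathcal{U}_a(\Q)$ is finite for every $a$.

Suppose that $m$ has more than $2c_1$ solutions, and choose $\nu$ of them with distinct ratios. Write $w_i=z_i^d/a_i$, where $z_i\in\Z$ and $1/a_i$ is a $d$-th power free integer supported on the given primes. Then $a_iF(x_i/z_i,y_i/z_i)=m$ for all $i$, which gives a point of $\mathcal{U}_a(\Q)$. There are finitely many possible $a$, hence finitely many such $m$.

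\emph{Small degree.} It remains to find, for each $3\le d<d_0$, a bound that depends only on $d$. Apply Conjecture \ref{ConjVojta} to $X=(\Pro^1)^{4d}$, with $D$ the sum of the pull-backs of $\{0,1,\infty\}$ from the factors, $L=K_X+D$, $s=d^3$ and $\epsilon=1/2$. The exceptional set $W$ depends only on $d$. Its affine part lies in the zero set of a non-zero polynomial, whose degree we call $c(d)$.

Let $\sigma$ be a M\"obius transformation sending three zeros of $F$ to $0,1,\infty$. It is defined over a field of degree at most $d^3$. Let $\mathcal{A}_m\subset\mathbb{A}^1(\overline\Q)$ be the set of the points $\sigma(x:y)$, where $(x,y,w)$ runs over the solutions for $m$. In what follows, $O(1)$ depends on $F$ and the $p_i$.

Since $|m|\le|F(x,y)|$, each point of $\mathcal{A}_m$ has height at least $\frac1d\log|m|-O(1)$. Outside finitely many primes depending on $F$, it meets $\{0,1,\infty\}$ only above primes dividing $mp_1\cdots p_r$. So every $P\in\mathcal{A}_m^{4d}$ satisfies
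$$
h_L(P)\ge4\log|m|-O(1),\qquad N^{(1)}(D,P)\le\log|m|+O(1),\qquad\disc(P)=O(1).
$$
For large $|m|$, these estimates violate Vojta's inequality unless $P\in W$. Thus our polynomial vanishes on the grid $\mathcal{A}_m^{4d}$, and so $\#\mathcal{A}_m\le c(d)$.

The theorem follows with $c_0=2\max\{c_1,c(3),\dots,c(d_0-1)\}$. \qed

\end{document}
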